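\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Coker}{Coker}
\newcommand{\md}{\hbox{-}{\rm mod}}
\newcommand{\cC}{{\cal C}}
\newcommand{\cD}{{\cal D}}
\newcommand{\cN}{{\cal N}}
\newcommand{\cO}{{\cal O}}
\newcommand{\cV}{{\cal V}}
\newcommand{\cX}{{\cal X}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\gen}[1]{\langle #1\rangle}
\newcommand{\step}[1]{\medskip\noindent\emph{#1}}

\begin{document}
\title{\bf Tame and wild theorem for extension-closed categories of modules}
\author{Claude}
\date{Autonomous unpublished manuscript}
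\maketitle

\begin{abstract}
\noindent
Let $\Lambda$ be a finitely generated algebra over an algebraically closed field. We prove that every category of finite-dimensional $\Lambda$-modules closed under extensions and direct summands is either tame or wild, and not both. The same holds for the subcategories defined by the vanishing of a finitely presented functor. In the tame case we obtain parametrizations by representation embeddings and a form of Crawley-Boevey's homogeneity theorem. In this generality the parameter curves need not be rational. The proofs use the differential operators commuting with a family of modules in place of reductions of bocses.
\end{abstract}

\section{Introduction}

Throughout, $k$ is an algebraically closed field of any characteristic and $\Lambda$ is a finitely generated $k$-algebra. We write $\Lambda\md$ for the category of finite-dimensional left $\Lambda$-modules. Subcategories are full and closed under isomorphisms. The word \emph{almost} allows finitely many exceptional isomorphism classes, or finitely many exceptional points of a curve.

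\begin{definition}
Let $R$ be a finitely generated commutative $k$-domain. A \emph{family} over $R$ is a $\Lambda$-$R$-bimodule $Z$ which is free of finite rank over $R$. Its \emph{fibre} at a closed point $s$ is $Z_s=Z\otimes_RR/\fm_s$. We call $R$ a \emph{curve} if it is regular of dimension one. In that case $Z_s[r]=Z\otimes_RR/\fm_s^r$ is the $r$-th \emph{thickening} of $Z_s$.
\end{definition}

\begin{definition}\label{D:tame}
Let $\cC\subseteq\Lambda\md$ be closed under direct sums and summands.
\begin{enumerate}
\item $\cC$ is \emph{tame} if, for each $d$, there are finitely many families over curves such that almost every $d$-dimensional indecomposable of $\cC$ is isomorphic to one of their fibres.
\item $\cC$ is \emph{wild} if there is a $\Lambda$-$k\gen{a,b}$-bimodule, free of finite rank on the right, whose tensor functor maps $k\gen{a,b}\md$ into $\cC$ and preserves indecomposables and isomorphism classes.
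\end{enumerate}
\end{definition}

Bautista, P\'erez and Salmer\'on \cite{BPS} proved that the category ${\cal F}(\Delta)$ of modules filtered by a homological system $\Delta$ over a finite-dimensional algebra is tame or wild, with rational curves in the tame case. Here $\Delta$ is a finite preordered set of indecomposables in which homomorphisms go weakly upwards and extensions go strictly upwards. We dispense with the order, with the finite set $\Delta$, and with the finite dimension of the algebra.

To treat two classes of subcategories at once, we fix a morphism $U\to U'$ of finitely presented $\Lambda$-modules and the functor
$$F=\Coker\big(\Hom_\Lambda(U',-)\longrightarrow\Hom_\Lambda(U,-)\big).$$
The case $F=0$ is allowed, and is the main one.

\begin{theorem}\label{T:main}
Let ${\cal E}\subseteq\Lambda\md$ be any subcategory closed under extensions and direct summands, and let $\cC=\{M\in{\cal E}\mid F(M)=0\}$. Then $\cC$ is tame or wild, and it is not both.
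\end{theorem}

With $F=0$, this covers the closure of ${\cal F}(\Delta)$ under summands for an arbitrary set of modules $\Delta$. It also covers all torsion classes, torsion-free classes, wide subcategories and resolving subcategories, and $\Lambda\md$ itself. With ${\cal E}=\Lambda\md$, it covers the constructible subcategories of Schlegel \cite{S}, which need not be closed under extensions.

The dichotomy comes from a statement about single modules. Let $\gen M$ be the category of those modules killed by $F$ which are direct summands of modules having a finite filtration with all factors isomorphic to $M$.

\begin{theorem}\label{T:uniform}
For each $d$ there are finitely many families over curves with the following property. For almost every $d$-dimensional indecomposable $M$ with $F(M)=0$, either $M$ is isomorphic to one of their fibres or $\gen M$ is wild.
\end{theorem}

The next two results correspond to the strict tameness and the homogeneity theorem of \cite{BPS}. In both, $\cC$ is as in (\ref{T:main}).

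\begin{theorem}\label{T:strict}
If $\cC$ is tame, then for each $d$ there are finitely many families $Z^i$ over curves $R_i$, and sets $\Omega_i$ of points of $R_i$, such that:
\begin{enumerate}
\item almost every indecomposable of $\cC$ of dimension at most $d$ is isomorphic to some $Z^i_s[r]$ with $s\in\Omega_i$;
\item on the finite-dimensional $R_i$-modules supported in $\Omega_i$, the functor $Z^i\otimes_{R_i}-$ takes values in $\cC$ and preserves indecomposables and isomorphism classes.
\end{enumerate}
If $\cC$ meets every module variety in a constructible set, as ${\cal F}(\Delta)$ does for finite $\Delta$, we can take for $\Omega_i$ the set of all points of $R_i$.
\end{theorem}

\begin{theorem}\label{T:AR}
Let $\cC$ be tame and $d\leq d'$. For almost every $d$-dimensional indecomposable $M\in\cC$ there is a non-split exact sequence
$$0\longrightarrow M\longrightarrow M'\longrightarrow M\longrightarrow0$$
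in $\cC$ such that every non-retraction $M''\to M$, with $M''\in\cC$ and $\dim M''\leq d'$, factors through $M'\to M$. If $\Lambda$ is finite-dimensional and $\cC$ is contravariantly finite and resolving, then almost every such $M$ admits an almost split sequence of this form in $\cC$.
\end{theorem}

One conclusion of \cite{BPS} does not extend, and we do not reprove it for homological systems: the rationality of the curves. Example (\ref{E:elliptic}) shows that (\ref{T:main}) becomes false if rational curves are required, even for finite-dimensional $\Lambda$.

The dichotomy and the homogeneity theorem for finite-dimensional algebras are due to Drozd \cite{D} and Crawley-Boevey \cite{CB}; see also \cite{GNRSV}. Drozd and Greuel \cite{DG} extended the dichotomy to open subcategories of representations of bocses. Iovanov \cite{I} deals with coalgebras and infinite-dimensional algebras, parametrizing the modules with prescribed composition factors. Schlegel \cite{S} studies the Brauer-Thrall conjectures for constructible subcategories, and our (\ref{L:F}) is close to his use of curves. Chen, Chen, Wen and Xia \cite{CCWX} use the first-order self-extensions defined by a family to prove the converse of Crawley-Boevey's theorem for finite-dimensional algebras.

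Our strategy is as follows. To a family over a curve we attach the ring of differential operators commuting with $\Lambda$, and an artinian quotient $\overline E$ of it (\S4). If $\overline E$ is not semisimple, almost every fibre generates a wild category (\S5). If it is semisimple, the fibres are thickenings of the fibres of very simple families (\S6). A two-parameter family of indecomposables always leads to a curve of the first kind (\S7). Since $\cC$ may be only Zariski dense in such a family, we need a form of wildness that survives specialization (\S3). The dichotomy theorems cited above are not used.

\section{Families and generic morphisms}

In this section we describe the morphisms between the modules defined by two families. Points are closed points, and \emph{general} means in a dense open set. To \emph{shrink} $R$ is to invert a non-zero element. We write $R_s$ for the local ring at $s$ and $Z_{(s)}=Z\otimes_RR_s$. The variety of $d$-dimensional modules is ${\rm mod}_d$, and $G=GL_d(k)$ acts on it.

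We use Chevalley's theorem and generic freeness freely. For instance, the indecomposables form a constructible set, and so do the pairs $(s,t)$ with $Z_s\cong Z'_t$. For two families over the same $R$, the formation of $\Hom_{\Lambda\otimes R}$ commutes with passage to general fibres.

Let $Z,Z'$ be families over $R,R'$, on which $\Lambda$ acts by matrices $\rho(\lambda),\rho'(\lambda)$. For arbitrary modules $N,N'$ over $R,R'$, the space $\Hom_k(N,N')$ is an $R'\otimes R$-module via $(r'\otimes r)D=r'Dr$. A linear map $Z\otimes_RN\to Z'\otimes_{R'}N'$ is a matrix $f$ with entries in this module. It is $\Lambda$-linear iff $\rho'(\lambda)f=f\rho(\lambda)$ for $\lambda$ in a finite set of generators of $\Lambda$. This linear system presents a finitely generated $R'\otimes R$-module $Q(Z,Z')$, and
$$\Hom_\Lambda(Z\otimes_RN,Z'\otimes_{R'}N')=\Hom_{R'\otimes R}\big(Q(Z,Z'),\Hom_k(N,N')\big).$$

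The formation of $Q(Z,Z')$ commutes with pulling back the families, and its fibre at $(t,s)$ is dual to $\Hom_\Lambda(Z_s,Z'_t)$. So it is locally free exactly where this space has its least dimension. For $Z=Z'$ we write $Q(Z)$, and we denote that least dimension by $h(Z)$. We set
$$\delta(Z)=\dim\End_\Lambda(Z_s)-h(Z),\qquad s\hbox{ general}.$$
The diagonal ideal of $R\otimes R$, or of a localization of it, is denoted by $I$. The identity of $Z$ corresponds to an epimorphism $\varepsilon:Q(Z)\to(R\otimes R)/I=R$.

\begin{definition}
A morphism $Z\otimes_RN\to Z'\otimes_{R'}N'$ is \emph{generic} if it is a sum of morphisms given by composites $Q(Z,Z')\to R'\otimes R\to\Hom_k(N,N')$.
\end{definition}

Generic morphisms are stable under composition with morphisms of the form $1\otimes u$, and they lift along epimorphisms onto $N'$. Suppose that a morphism takes $Q(Z,Z')$ into a module over a local ring $\cO$ of $R'\otimes R$, and factors through a free $\cO$-module. Clearing denominators shows that it is generic.

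\begin{lemma}\label{L:HS}
Let $Z$ have rank $d$, and suppose that $Z_s$ and $Z_t$ have no common indecomposable summand for general $(s,t)$. Then every composite of $2^d$ generic morphisms between modules $Z\otimes_RN$ is zero.
\end{lemma}

\begin{proof}
Put $n=2^d$. It suffices to consider morphisms given by solutions $\Psi_1,\dots,\Psi_n\in M_d(R\otimes R)$ of the linear system and by linear maps $D_1,\dots,D_n$. Consider the matrix
$$\Psi=\Psi_1(s_0,s_1)\cdots\Psi_n(s_{n-1},s_n)\in M_d(R^{\otimes(n+1)}).$$
The composite is obtained by applying $r_0\otimes\cdots\otimes r_n\mapsto r_0D_1r_1\cdots D_nr_n$ to its entries. At a general point, $\Psi$ is a composite of $2^d$ radical morphisms between $d$-dimensional modules, so it vanishes by the Harada-Sai lemma \cite{ARS}(VI.1). Since $R^{\otimes(n+1)}$ is a domain, $\Psi=0$.
\end{proof}

\begin{lemma}\label{L:F}
Suppose that $F$ kills a dense set of fibres of $Z$. Then, for general $s$, the functor $N\mapsto\Hom_\Lambda(U,Z\otimes_RN)$ is exact on $R_s$-modules, and $F(Z\otimes_RN)=0$ for all $R_s$-modules $N$.
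\end{lemma}

\begin{proof}
With $Z^*=\Hom_R(Z,R)$, we have $\Hom_\Lambda(U,Z\otimes_RN)=\Hom_R(Z^*\otimes_\Lambda U,N)$, and likewise for $U'$. Shrink $R$ so that the source, target and cokernel of $Z^*\otimes_\Lambda U\to Z^*\otimes_\Lambda U'$ are free. This map is injective on some fibre, so it is a split monomorphism.
\end{proof}

In \S\S4--6 we consider only families satisfying the hypothesis of (\ref{L:F}). Notice that $M'\in\gen M$ implies $\gen{M'}\subseteq\gen M$. If $\cC$ is as in (\ref{T:main}) and $M\in\cC$, then $\gen M\subseteq\cC$.

\section{Split embeddings}

In this section we introduce a form of wildness, akin to controlled wildness \cite{H}, which is expressed by finitely many equations. Let $H$ be the path algebra of the quiver with vertices $0,1,\dots,5$ and one arrow $0\to i$ for each $i\geq1$. An $H$-module $Y$ is given by linear maps $y_i:Y_0\to Y_i$.

\begin{definition}
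Let $X$ be a finite-dimensional $\Lambda$-$H$-bimodule, projective over $H$. It is a \emph{split embedding of index $n$} if there are linear maps
$$\Phi:\Hom_\Lambda(X\otimes_HY,X\otimes_HY')\longrightarrow\Hom_H(Y,Y'),\qquad Y,Y'\in H\md,$$
which preserve composition and satisfy $\Phi(1\otimes u)=u$, and such that every composite of $n$ morphisms killed by $\Phi$ is zero.

A module $M$ is \emph{mild} if $F(M)=0$ and there is no split embedding $X$ with $X\otimes_HY\in\gen M$ for all $Y\in H\md$.
\end{definition}

If $M$ is mild, so is every module in $\gen M$.

\begin{lemma}\label{L:wild}
If $F(M)=0$ and $M$ is not mild, then $\gen M$ is wild.
\end{lemma}

\begin{proof}
A split embedding preserves isomorphism classes because of $\Phi$. It preserves indecomposables because $\Phi$ is surjective with nilpotent kernel on endomorphism algebras. Compose it with the functor sending a $k\gen{a,b}$-module $N$ to the $H$-module with $Y_0=N^2$, $Y_i=N$ and maps $(1,0)$, $(0,1)$, $(1,1)$, $(1,a)$, $(1,b)$. This functor is full and faithful. The composite is given by a bimodule which is free of finite rank over $k\gen{a,b}$.
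\end{proof}

\begin{lemma}\label{L:constr}
The modules in ${\rm mod}_d$ which are not mild form a countable union of constructible sets ${\cal W}_n$. The same sets describe the non-mild modules after extending $k$ to any algebraically closed field.
\end{lemma}

\begin{proof}
Let ${\cal W}_0=\{M\mid F(M)\neq0\}$. For $n\geq1$, let ${\cal W}_n$ consist of those $M$ for which there is a split embedding $X$, of index $n$ and dimension at most $n$, such that:
\begin{enumerate}
\item for each simple $H$-module $Y$, the module $X\otimes_HY$ is a summand of a module filtered by at most $n$ copies of $M$;
\item $F(X\otimes_HY)=0$ for all $Y$.
\end{enumerate}
Since $X\otimes_H-$ is exact, the union of the ${\cal W}_n$ is the set of non-mild modules. By quantifier elimination for algebraically closed fields, it suffices to express each ${\cal W}_n$ by a first-order formula over $k$ which is valid over all extensions. This is clear for ${\cal W}_0$ and for condition 1. With $X^*=\Hom_H(X,H)$, condition 2 says that $X^*\otimes_\Lambda U\to X^*\otimes_\Lambda U'$ is a split monomorphism of finite-dimensional $H$-modules.

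It remains to express the existence of $\Phi$. Put $C=X^*\otimes_\Lambda X$, a finite-dimensional $H$-coring with counit $\varepsilon$ and comultiplication $\mu$. By adjunction,
$$\Hom_\Lambda(X\otimes_HY,X\otimes_HY')=\Hom_H(C\otimes_HY,Y').$$
Here $1\otimes u$ becomes $u(\varepsilon\otimes1)$, and the composite of $f$ followed by $g$ becomes $g(1\otimes f)(\mu\otimes1)$. Any $\Phi$ as in the definition is natural in $Y$ and $Y'$. So, by Yoneda's lemma, it has the form $\Phi(f)=f(\gamma\otimes1)$ for a bimodule morphism $\gamma:H\to C$. The three requirements on $\Phi$ are equivalent to
$$\varepsilon\gamma=1,\qquad\mu\gamma(1)=\gamma(1)\otimes\gamma(1),\qquad\big(C\longrightarrow C^{\otimes n}\longrightarrow(C/\gamma H)^{\otimes n}\big)=0,$$
where the first arrow is the iterated comultiplication. Sufficiency is immediate. For necessity, test the requirements on $1\otimes1_H$, on the identity maps of the modules $C\otimes_HY$, and on the projections $C\otimes_HY\to(C/\gamma H)\otimes_HY$, respectively. These are first-order conditions.
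\end{proof}

\section{Differential endomorphisms}

In this section $Z$ is a family over a curve $R$ with fraction field $K$, and $Z_K=Z\otimes_RK$. We study the $\Lambda$-endomorphisms of $Z_K$ which are differential operators.

The ring $K\otimes K$ is a Dedekind domain. Let $\cO$ be its localization at $I$. If $t\in K$ is a separating element, then $t\otimes1-1\otimes t$ is a uniformizer of $\cO$, and it acts on operators as $\partial=[t,-]$. Let $\cD$ be the ring of differential operators on $K$, that is, the elements of $\End_k(K)$ killed by a power of $I$. Since $\End_k(K)$ is an injective $K\otimes K$-module, $\cD$ is the injective hull of the simple $\cO$-module $K$. Put
$$E=E(Z)=\Hom_\cO(Q(Z)_I,\cD).$$
This is the algebra of $\Lambda$-endomorphisms of $Z_K$ killed by a power of $I$. It contains $K$.

The module $Q(Z)_I$ is the direct sum of $\cO^{h(Z)}$ and its torsion submodule. The elements of $E$ vanishing on the torsion form the largest divisible submodule $\cN\cong\cD^{h(Z)}$ of $E$, and they are generic morphisms. The quotient $\overline E=E/\cN$ is the Matlis dual of the torsion, so it is finite-dimensional over $K$ on either side.

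\begin{lemma}\label{L:ideal}
$\cN$ is an ideal of $E$, and its powers are divisible.
\end{lemma}

\begin{proof}
If $\partial^ma=0$, the Leibniz rule gives
$$a\,\partial^nc=\sum_{j<m}(-1)^j\binom nj\partial^{\,n-j}\big((\partial^ja)c\big),$$
and there is a similar formula for $(\partial^nc)a$. Both assertions follow, since $\cN=\bigcap_n\partial^nE$ and $\cN=\partial^n\cN$.
\end{proof}

\begin{definition}
The family $Z$ is \emph{moving} if $\cN$ is nilpotent. It is \emph{clean} if, moreover, the artinian ring $\overline E$ is semisimple.
\end{definition}

A family satisfying the hypothesis of (\ref{L:HS}) is moving. For the rest of this section $Z$ is moving, and $J\subseteq E$ is the inverse image of the radical of $\overline E$. It is a nilpotent ideal.

\begin{lemma}\label{L:Sigma}
We have $E=\Sigma\oplus J$ for a subalgebra $\Sigma=\prod_jM_{n_j}(L_j)$, where the $L_j$ are function fields in one variable over $k$. If $Z$ is clean, we can choose $\Sigma$ to contain $K$ and the projections of a given decomposition of $Z$ as a direct sum of families.
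\end{lemma}

\begin{proof}
Let $\Sigma'$ be a simple factor of $E/J$ and $L$ its centre. Right multiplication embeds $\Sigma'^{\,op}$ in a matrix algebra over $K$, so $\Sigma'$ satisfies a polynomial identity. By Kaplansky's theorem it is finite-dimensional over $L$. A residue field of the commutative subring $KL$ is finite over both $K$ and $L$. Hence $L$ is a function field in one variable, and $\Sigma'$ is a matrix algebra over $L$ by Tsen's theorem.

Each $L_j\otimes L_j$ is a Dedekind domain, so the second Hochschild cohomology of $E/J$ vanishes for all coefficients. Thus $E\to E/J$ has an algebra section.

Now let $J=\cN$, and let $K'=K\times\cdots\times K$ be generated by $K$ and the given projections. The inclusion $K'\to E$ and its composite with the projection onto $\Sigma$ are congruent modulo $\cN$. If two algebra maps $K'\to E$, one of them the inclusion, are congruent modulo $\cN^a$, their difference induces a derivation $K'\to\cN^a/\cN^{a+1}$. This bimodule is injective over $K'\otimes K'$ by (\ref{L:ideal}), so the derivation is inner. Conjugating the second map by an element of $1+\cN^a$ gives a congruence modulo $\cN^{a+1}$. After finitely many steps we get a conjugate of $\Sigma$ containing $K'$.
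\end{proof}

Fix $\Sigma$, let $e_j$ be the first diagonal matrix unit of its $j$-th factor, and choose curves $R_j$ with fraction fields $L_j$. For a point $s$ of $R$ with local coordinate $x$, put
$$T=T_s=\{D\in E\mid DZ_{(s)}\subseteq Z_{(s)}\},\qquad J_s=T\cap J,\qquad\Sigma_s=T\cap\Sigma.$$
An element of $\cD$ is a finite $K$-linear combination of Hasse derivatives. Hence each $D\in E$ lies in $T_s$ for almost all $s$. Moreover, for every $s$, both $x^nD$ and $Dx^n$ lie in $T_s$ when $n$ is large.

\begin{lemma}\label{L:local}
For almost all $s$ the following hold.
\begin{enumerate}
\item $T/(T\cap\cN)$ is a finitely generated left $R_s$-module.
\item $T=\Sigma_s\oplus J_s$ and $\Sigma_s=\prod_jM_{n_j}(O_j)$, where $O_j$ is the semilocal ring of $R_j$ at a finite non-empty set of points. Each point of $R_j$ occurs for only finitely many $s$.
\item Every $\Lambda$-morphism $Z_{(s)}\to Z_{(s)}/x^nZ_{(s)}$ which kills some $x^mZ_{(s)}$ is induced by an element of $T$.
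\end{enumerate}
\end{lemma}

\begin{proof}
Write $Q=Q(Z)$.

(1) The class of $D\in T$ modulo $\cN$ is determined by its restriction to the torsion submodule of $Q$. This restriction takes values in the operators of some fixed bounded order which preserve $R_s$. Those operators form a finitely generated $R_s$-module.

(2) For almost all $s$, the ring $T$ contains the finitely generated algebra $\prod_jM_{n_j}(R_j)$. So its image in $E/J$ is $\prod_jM_{n_j}(O_j)$, with $R_j\subseteq O_j\subseteq L_j$. By (1) and Nakayama's lemma, $O_j\neq L_j$. Thus $O_j$ is a Dedekind domain whose maximal ideals correspond to certain points of $R_j$.

Fix $\theta\in R\setminus k$, with image $\theta_j$ in $M_{n_j}(L_j)$. For $c\in k$ different from $\theta(s)$, the element $\theta-c$ is a unit of $T$. Hence $\theta(s)$ is the only eigenvalue of $\theta_j$ modulo any maximal ideal of $O_j$. All these ideals therefore contain $\det(\theta_j-\theta(s))\neq0$, so they are finite in number. Each of them determines $\theta(s)$, and so occurs for finitely many $s$.

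Finally, $O_j$ is a localization of $R_j$, and an element of $T$ which is invertible modulo the nilpotent ideal $J_s$ is invertible. So $\prod_jM_{n_j}(O_j)\subseteq T$, which proves (2).

(3) Apply generic freeness to the finitely generated module ${\rm gr}_IQ$ over the finitely generated $R$-algebra ${\rm gr}_I(R\otimes R)$. For almost all $s$, the localizations $P_a=(Q/I^aQ)_s$ are then free over $R_s$ for all $a$. The two actions of $R$ give the same localization, since $I$ acts nilpotently. For any $R_s$-module $N$ we have
$$\Hom_{R\otimes R}\big(Q/I^aQ,\Hom_k(R_s,N)\big)=\Hom_{R_s}(P_a,N).$$
The given morphism is killed by some $I^a$, so it is an element of $\Hom_{R_s}(P_a,R_s/x^n)$. It lifts to $\Hom_{R_s}(P_a,R_s)$. Regarded as an element of $\Hom_{R_s}(P_a,K)\subseteq E$, the lift lies in $T$.
\end{proof}

Fix $s$ as in (\ref{L:local}) and (\ref{L:F}). Let $P$ be a finite direct sum of modules $eZ_{(s)}$, with $e\in T$ idempotent. An endomorphism $A$ of $P$ given by a matrix over $T$ is \emph{regular} if it has an inverse over $E$.

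\begin{lemma}\label{L:coker}
Let $A$ and $A'$ be regular endomorphisms of $P$ and $P'$.
\begin{enumerate}
\item $\Coker A\in\gen{Z_s}$.
\item Every $\Lambda$-morphism $\Coker A'\to\Coker A$ is induced by a matrix $g$ over $T$ with $gA'=A\tilde g$, for some $\tilde g$ over $T$. It is zero iff $g=Am$ for some $m$ over $T$.
\end{enumerate}
\end{lemma}

\begin{proof}
Adding identity maps of complements, we may assume that $P$ and $P'$ are sums of copies of $Z_{(s)}$. For large $n$, the matrices $B=A^{-1}x^n$ and $C=x^nA^{-1}$ have entries in $T$. We have
$$\begin{pmatrix}1&0\\-C&1\end{pmatrix}\begin{pmatrix}x^n&A\\0&x^n\end{pmatrix}\begin{pmatrix}1&0\\-B&1\end{pmatrix}=\begin{pmatrix}0&A\\-x^nB&0\end{pmatrix}.$$
So $\Coker A$ is a direct summand of an extension of $P/x^nP$ by itself, and this extension is filtered by copies of $Z_s$.

The matrix $C$ induces a morphism $\Coker A\to P/x^nP$. Let $f$ be a morphism into $\Coker A$, and suppose that $Cf$ lifts to a morphism $g_1$ into $P$. As $x^nP=CAP$, the image of $g_1$ lies in $CP$, and $C^{-1}g_1$ is a lift of $f$ to $P$.

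By (\ref{L:F}) this applies to every $f:U\to\Coker A$. Since $F(P)=0$, we get $F(\Coker A)=0$, which completes (1).

By (\ref{L:local})(3) it also applies to any composite $P'\to\Coker A'\to\Coker A$, because such a map kills $x^mP'$ for large $m$. The lift $g=C^{-1}g_1$ is a matrix over $E$ which maps $P'$ into $P$, so it is a matrix over $T$. The same holds for $\tilde g=A^{-1}gA'$ and, if the morphism is zero, for $m=A^{-1}g$.
\end{proof}

\section{Families which are not clean}

This section constructs the split embeddings. The matrices are of the kind familiar from wildness proofs for invariant subspaces of nilpotent operators; compare \cite{RS}.

\begin{proposition}\label{P:dirty}
If a family $Z$ over a curve is moving and not clean, then almost all its fibres are not mild.
\end{proposition}

\begin{proof}
\emph{Step 1: Choice of coefficients.}
Since $J$ is nilpotent and $J\neq\cN$, we have $J\neq J^2+\cN$. Choose $e=e_j$ and $e'=e_{j'}$, possibly equal, with $e\big(J/(J^2+\cN)\big)e'\neq0$. This is a module over $L_j\otimes L_{j'}$, finite-dimensional over $L_j$. A simple quotient of it is a field $L$, finite over both $L_j$ and $L_{j'}$. We obtain a surjective $L_j$-$L_{j'}$-linear map
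$$c:eJe'\longrightarrow L$$
which kills $eJ^2e'$ and $e\cN e'$. Even when $j=j'$, the left and right actions may give different embeddings in $L$.

Take $s$ as in (\ref{L:coker}) with $c(eJ_se')\neq0$; this excludes finitely many points. Write $O=O_j$ and $O'=O_{j'}$. By (\ref{L:local})(1), $c(eJ_se')$ is a finitely generated $O$-module. It is stable under $O'$, so $O'$ is integral over $O$ inside $L$.

Choose a maximal ideal $\fp=\pi O$ of $O$ and a discrete valuation ring $\cV$ of $L$ dominating $O_\fp$, with valuation $v$. Then $\cV$ contains $O'$ and lies over a maximal ideal $\fp'=\pi'O'$. Choose $\varphi\in eJ_se'$ with $v(c(\varphi))$ minimal, and rescale $c$ so that
$$c(\varphi)=1,\qquad c(eJ_se')\subseteq\cV.$$
Finally, fix an odd integer $b$ with $b\,v(\pi')>4\,v(\pi)$.

\step{Step 2: The functor.}
For $Y\in H\md$ put
$$P(Y)=\Big(\bigoplus_{i=1}^5eZ_{(s)}\otimes_kY_i\Big)\oplus\big(e'Z_{(s)}\otimes_kY_0\big).$$
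Write each matrix $g$ over $T$ as $g^0+g^1$, according to $T=\Sigma_s\oplus J_s$. Define $A(Y)=A^0+A^1$, where $A^0$ is diagonal and the only non-zero blocks are
$$A^0_{ii}=\pi^{2i},\qquad A^0_{00}=\pi'^{\,b},\qquad A^1_{i0}=\pi^{i-1}\varphi\otimes y_i\qquad(1\leq i\leq5).$$
The endomorphism $A(Y)$ is regular and natural in $Y$. So $Y\mapsto\Coker A(Y)$ is an exact functor, with values in $\gen{Z_s}$ by (\ref{L:coker}). It is therefore $X\otimes_H-$ for a finite-dimensional bimodule $X$ which is projective over $H$.

\step{Step 3: Definition of $\Phi$.}
Put $A=A(Y)$ and $A'=A(Y')$. Represent a morphism $f:\Coker A\to\Coker A'$ by $g$, with $gA=A'\tilde g$. Then $g^0A^0=A'^0\tilde g^0$. Hence $g^0$ induces a morphism of right $\Sigma_s$-modules
$$f^0:\bigoplus_{i=0}^5C_i\otimes Y_i\longrightarrow\bigoplus_{i=0}^5C_i\otimes Y'_i,$$
where $C_0=e'\Sigma_s/\pi'^{\,b}\Sigma_s$ and $C_i=e\Sigma_s/\pi^{2i}\Sigma_s$ for $i\geq1$. By (\ref{L:coker})(2), $f^0$ depends only on $f$, and its formation preserves composition.

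The $C_i$ are finite-dimensional indecomposables, pairwise non-isomorphic because $b$ is odd. So $f^0$, modulo the radical, is a tuple $\Phi(f)$ of linear maps $\Phi_i:Y_i\to Y'_i$. Explicitly, $\Phi_i$ is $g^0_{ii}$ reduced modulo $\fp$, or modulo $\fp'$ when $i=0$. Clearly $\Phi$ preserves composition and $\Phi(1\otimes u)=u$.

The radical of $\End(\bigoplus C_i)$ is nilpotent. So a composite $f$ of sufficiently many morphisms killed by $\Phi$ has $f^0=0$, the number being independent of the $H$-modules involved. Then $g^0=A'^0m$ for a matrix $m$ over $\Sigma_s$, and $f$ is represented by the matrix $g-A'm$ over $J_s$. Since $J$ is nilpotent, the kernel of $\Phi$ is nilpotent.

\step{Step 4: $\Phi(f)$ is a morphism of $H$-modules.}
From $g^0A^0=A'^0\tilde g^0$ we get $\tilde g^0_{00}=g^0_{00}$, and also that $g^0_{il}$ is divisible by $\pi^{2(i-l)}$ for $1\leq l<i$. We further have
$$g^0A^1+g^1A^0\equiv A'^0\tilde g^1+A'^1\tilde g^0\pmod{J^2}.$$
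Applying $c$ to the block $(i,0)$ gives an identity of matrices over $\cV$:
$$\sum_{l=1}^5\pi^{l-1}g^0_{il}\,y_l+c(g^1_{i0})\,\pi'^{\,b}=\pi^{2i}c(\tilde g^1_{i0})+\pi^{i-1}y'_i\,g^0_{00}.$$
For $l>i$ the $l$-th summand is divisible by $\pi^i$. For $l<i$ it is divisible by $\pi^{2i-l-1}$, hence also by $\pi^i$. The two terms involving $c$ have valuation greater than $(i-1)v(\pi)$. Dividing by $\pi^{i-1}$ and reducing modulo the maximal ideal of $\cV$ gives $\Phi_iy_i=y_i'\Phi_0$.

Thus $X$ is a split embedding, and $Z_s$ is not mild.
\end{proof}

\section{Clean families}

In this section we show that the fibres of a clean family are built from the following ones.

\begin{definition}
A family $V$ over a curve is \emph{primitive} if its general fibre is indecomposable and the torsion submodule of $Q(V)_I$ has length one. Two primitive families are \emph{equivalent} if they have infinitely many isomorphism classes of fibres in common.
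\end{definition}

Being primitive is preserved and reflected by pulling back along a generically \'etale map of curves.

\begin{lemma}\label{L:prim}
Let $V$ be primitive over $R$, and $h=h(V)$. Then $\delta(V)=1$ and $V$ satisfies the hypothesis of (\ref{L:HS}). After shrinking $R$, the following hold.
\begin{enumerate}
\item Each isomorphism class occurs for only finitely many fibres.
\item For finite-dimensional $N,N'$ supported at one point $s$, every morphism $V\otimes_RN\to V\otimes_RN'$ is the sum of a generic morphism and some $1\otimes u$. The generic morphisms generate a nilpotent ideal in the category of these modules.
\item $V_s[r]$ is indecomposable and lies in $\gen{V_s}$, and $\dim\End_\Lambda(V_s[r])=hr^2+r$. For general $(s,t)$, we have $\dim\Hom_\Lambda(V_s[r],V_t[r])=hr^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $Q(V)_I\cong\cO^h\oplus\cO/I$, so $\delta(V)=1$. Hence $V_s\not\cong V_t$ for general $(s,t)$. This gives (1) and the hypothesis of (\ref{L:HS}).

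In particular $1\notin\cN$, so $\varepsilon$ is non-zero on the torsion of $Q(V)_I$. For almost all $s$, therefore, $Q(V)$ is near $(s,s)$ the direct sum of a free module of rank $h$ and a submodule mapped isomorphically onto $R$ by $\varepsilon$. This gives the first assertion of (2) and the dimension of the endomorphism algebra. The ideal generated by the generic morphisms is then spanned by their products, so it is nilpotent by (\ref{L:HS}). Modulo this ideal, $\End_\Lambda(V_s[r])$ is a quotient of $R/\fm_s^r$, so it is local. The remaining assertions follow from (\ref{L:F}) and the local freeness of $Q(V)$ at a general point.
\end{proof}

\begin{proposition}\label{P:clean}
Let $W^1,\dots,W^n$ be families over a curve $R$, with indecomposable general fibres, and suppose that $Z=\bigoplus_iW^i$ is clean. Then there are primitive families $V^{(i)}$ and finite-to-one maps $s\mapsto s_i$, defined for almost all $s$, such that
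$$W^i_s\cong V^{(i)}_{s_i}[\delta(W^i)]\qquad\hbox{and}\qquad V^{(i)}_{s_i}\in\gen{Z_s}.$$
If $Q(W^i,W^l)_I$ is not free, then $V^{(i)}=V^{(l)}$ and $s_i=s_l$.
\end{proposition}

\begin{proof}
By (\ref{L:Sigma}), we have $E=\Sigma\oplus\cN$ with $\Sigma$ containing $K$ and the projections $f_i$ onto the $W^i$. For almost all $s$, then, $\Sigma_s$ contains $R_s$ and the $f_i$.

\step{Step 1: The families $V^j$.}
Let $V^j$ be the $R_j$-span of the elements $e_j\sigma z$, where $\sigma$ runs over the matrix units of $\Sigma$ and $z$ over a basis of $Z$. It spans $e_jZ_K$ over $L_j$. After shrinking $R_j$, it is free and $\Lambda$-stable, so it is a family over $R_j$. For almost all $s$, the elements $z$ generate $Z_{(s)}$ over $\Sigma_s$. Hence
$$e_jZ_{(s)}=V^j\otimes_{R_j}O_j.$$
For a maximal ideal $\fp=\pi O_j$, the fibre $V^j_\fp$ is the cokernel of $\pi$ on $e_jZ_{(s)}$. It lies in $\gen{Z_s}$ by (\ref{L:coker}).

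\step{Step 2: $V^j$ is primitive.}
Write $e=e_j$ and $L=L_j$, and let $I_L$ be the diagonal ideal of $L\otimes L$. The algebra $B=E(V^j)$ is the $I_L$-power torsion of $e\End_\Lambda(Z_K)e$.

The bimodule $\Sigma B\Sigma\cong\Sigma e\otimes_LB\otimes_Le\Sigma$ is a union of sub-bimodules having finite filtrations whose factors are direct sums of copies of $M_{n_j}(L)$. As a $K$-bimodule, $M_{n_j}(L)\subseteq\Sigma$ is killed by a power of $I$. Hence $\Sigma B\Sigma\subseteq E$. Since $eEe=L\oplus e\cN e$, we get $B=L\oplus B'$, where $B'$ is the $I_L$-power torsion of $e\cN e$.

Each element of $E$ generates a $\Sigma$-bimodule of finite dimension over $K$. So $e\cN e$ is a torsion module over the Dedekind domain $L\otimes L$, and $B'$ is a direct summand of it. If $B'$ were not divisible, $e\cN e$ would have a quotient $L$. Then $\cN$ would have a quotient $M_{n_j}(L)$, which is a non-zero $\cO$-module of finite length. This contradicts the divisibility of $\cN$.

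Thus $B'$ is the largest divisible submodule of $B$, and the torsion of $Q(V^j)_{I_L}$ has length one. As $B'$ is a nilpotent ideal, $\End_{\Lambda\otimes L}(eZ_K)$ is the sum of $L$ and a nilpotent ideal. So the general fibre of $V^j$ is indecomposable.

\step{Step 3: The fibres.}
By Morita theory, $Z_{(s)}=\bigoplus_j\Sigma_se_j\otimes_{O_j}e_jZ_{(s)}$. Therefore
$$W^i_s\cong\bigoplus_jV^j\otimes_{R_j}N_{ij},\qquad N_{ij}=f_i\Sigma_se_j/xf_i\Sigma_se_j.$$
Each $N_{ij}$ has finite length over $O_j$. If $f_i\Sigma e_j\neq0$, then $N_{ij}$ is supported at every maximal ideal of $O_j$. Indeed, as in the proof of (\ref{L:local}), the element $\theta-\theta(s)\in xR_s$ acts nilpotently on $f_i\Sigma_se_j$ modulo that ideal.

Since $W^i_s$ is indecomposable, there is only one such index $j=j(i)$. Moreover, $O_j$ has a single maximal ideal $s_i$, and $W^i_s\cong V^j_{s_i}[r]$ for some $r$, which is determined by the ranks. The map $s\mapsto s_i$ is finite-to-one by (\ref{L:local})(2). So it takes any dense open set of pairs to a dense set of pairs, and (\ref{L:prim})(3) gives $\delta(W^i)=r$.

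Finally, $f_l\overline Ef_i$ is the Matlis dual of the torsion of $Q(W^i,W^l)_I$. If it is non-zero, then $j(i)=j(l)$.
\end{proof}

\begin{lemma}\label{L:equiv}
\begin{enumerate}
\item If $V$ and $V'$ are equivalent primitive families, then for almost all $s$ there is $t$ with $V_s[r]\cong V'_t[r]$ for all $r$.
\item Each primitive family is equivalent to one whose fibres are pairwise non-isomorphic.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The constructible set $\{(s,t)\mid V_s\cong V'_t\}$ contains a smooth affine curve $\Gamma$ dominating both factors. After shrinking $\Gamma$, the pullbacks of $V$ and $V'$ to it are isomorphic. At least one projection is separable, since the two function fields generate that of $\Gamma$. So the second thickenings of the general fibres of the pullback are indecomposable, by (\ref{L:prim}). If the other projection were inseparable, its differential would vanish and these thickenings would split. Hence both projections are generically \'etale, and they identify the thickenings.

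(2) Let $V$ be primitive, with base field $K$. By Rosenlicht's theorem \cite{R}, an irreducible $G$-variety has a dense $G$-stable open subset with a geometric quotient. Apply this to the closure of the union of the orbits of the fibres of $V$. We obtain a subfield $K'\subseteq K$, of finite index, such that two points in a suitable dense open set have isomorphic fibres iff they have the same image on the curve of $K'$. Enlarging $K'$ purely inseparably, we may assume that $K/K'$ is separable, say of degree $n$. Let $\widetilde K$ be a Galois closure.

The pullbacks of $V$ along the $K'$-embeddings $K\to\widetilde K$ have isomorphic general fibres, so they are generically isomorphic. Hence, regarding $V_K$ as a $\Lambda\otimes K'$-module,
$$V_K\otimes_{K'}\widetilde K\cong(V_K\otimes_K\widetilde K)^n.$$
It follows that $\End_{\Lambda\otimes K'}(V_K)$ modulo its radical is a form of $M_n(\widetilde K)$. By Tsen's theorem it is $M_n(K')$. A primitive idempotent gives a summand $V'$ with $V'\otimes_{K'}\widetilde K\cong V_K\otimes_K\widetilde K$. Spreading out $V'$ gives the required family.
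\end{proof}

\section{Tame and wild dichotomy}

In this section we prove (\ref{T:main}) and (\ref{T:uniform}). For an irreducible closed $G$-stable subset $\cX\subseteq{\rm mod}_d$, let $m(\cX)$ be the least codimension of an orbit in $\cX$.

We use Voigt's description of tangent spaces \cite{G}: a tangent vector to ${\rm mod}_d$ at $M$ defines a self-extension of $M$, and this extension splits iff the vector is tangent to the orbit of $M$.

\begin{proposition}\label{P:param}
For every $d$ the following hold.
\begin{enumerate}
\item If the mild indecomposables of $\cX$ are dense in $\cX$, then $m(\cX)\leq1$.
\item There are finitely many families over curves such that almost every mild indecomposable of dimension $d$ is isomorphic to one of their fibres.
\end{enumerate}
\end{proposition}

\begin{proof}
Item (2) follows from (1) by noetherian induction on closed $G$-stable subsets $\cX$. Indeed, we may assume that $\cX$ is irreducible and that its mild indecomposables are dense in it. Then $\cX$ has an open orbit, or a curve transversal to a general orbit meets every orbit of a dense $G$-stable open subset. The complement is a smaller closed set.

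We prove (1) by induction on $d$, for all algebraically closed fields at once. Suppose that $m(\cX)\geq2$.

\step{Step 1: Very general points.}
None of the constructible sets ${\cal W}_n\cap\cX$ of (\ref{L:constr}) is dense in $\cX$, and neither is the set of decomposable modules. These facts persist under field extension, so we may assume that $k$ is uncountable.

Consider the primitive families of rank less than $d$ which have infinitely many mild fibres. By the induction hypothesis, each of them has among its fibres almost all the fibres of a member of a fixed finite list of families. So they fall into finitely many equivalence classes. Choose representatives, and let ${\cal B}$ be the set of $d$-dimensional modules isomorphic to thickenings of their fibres. The $r$-th thickenings of a family over a curve $R$ are parametrized by $R$, through $(R\otimes R)/I^r$. Since $m(\cX)\geq2$, the set ${\cal B}\cap\cX$ is not dense in $\cX$.

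Call a point of $\cX$ \emph{very general} if it lies outside the closures of ${\cal B}\cap\cX$, of all the ${\cal W}_n\cap\cX$, and of the decomposable locus of $\cX$. Such points are mild and dense. An irreducible curve through a very general point contains infinitely many of them.

Choose a smooth very general point of $\cX$ whose orbit has maximal dimension. Through it, choose a smooth irreducible affine surface $S\subseteq\cX$ whose tangent plane meets the tangent space of the orbit in zero. Let $R$ be the coordinate ring of $S$ and $M$ the tautological family over $R$. After shrinking $S$, we have:
\begin{itemize}
\item all $M_s$ are indecomposable, and $\dim\End_\Lambda(M_s)$ is constant;
\item each non-zero tangent vector of $S$ defines a non-split self-extension, so $S$ meets every orbit in a finite set;
\item the conclusion of (\ref{L:F}) holds at every point.
\end{itemize}
Very general points are dense in $S$, and $M$ satisfies the hypothesis of (\ref{L:HS}). Put $h=h(M)$.

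\step{Step 2: $\delta(M)=1$.}
Choose very general $s,t\in S$ with $\dim\Hom_\Lambda(M_s,M_t)=h$, and an irreducible curve in $S$ through both. Let $W$ be the restriction of $M$ to a smooth affine open part of this curve. By semicontinuity, $h(W)=h$, so $\delta(W)=\delta(M)$.

The family $W$ is moving and has infinitely many mild fibres. So it is clean, by (\ref{P:dirty}). By (\ref{P:clean}), almost all its fibres are $\delta(M)$-th thickenings of fibres of a primitive family $V$, and $V$ has infinitely many mild fibres. If $\delta(M)\geq2$, then $V$ has rank less than $d$. By (\ref{L:equiv})(1), almost all fibres of $W$ would then lie in ${\cal B}$, which is impossible.

\step{Step 3: The structure of $Q(M)$.}
Fix a very general $s\in S$. Let $(\cO,\fm)$ now be the local ring of $S\times S$ at $(s,s)$, and let $Q=Q(M)\otimes\cO$. By Step 2, $Q$ has rank $h$, and $Q/IQ$ is free of rank $h+1$ over $\cO/I$.

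Choose generators $q_0,\dots,q_h$ of $Q$ with $\varepsilon(q_0)=1$ and $\varepsilon(q_i)=0$ for $i>0$. Their module of relations is contained in $I\cO^{h+1}$ and has rank one. Since $\cO$ is factorial, it equals $\mathfrak a\,w$, for an ideal $\mathfrak a$ and a vector $w=(w_0,\dots,w_h)$ with coprime entries.

A tangent vector $\xi$ of $S$ at $s$ defines a homomorphism $\cO\to k[\eta]/(\eta^2)$, which moves the first point and fixes the second. Restriction to $I$ identifies the tangent plane with the dual of $I/\fm I$. The self-extension defined by $\xi$ splits iff the identity of $M_s$ lifts. This means that the map $q_0\mapsto1$, $q_i\mapsto0$ from $Q$ to $k$ lifts to $k[\eta]/(\eta^2)$. As the relations have entries in $I$, this happens iff $\xi$ kills $\mathfrak aw_0$.

No $\xi\neq0$ does so. Hence $\mathfrak aw_0=I$, by Nakayama's lemma. The ideal $I$ has height two, so it lies in no proper principal ideal. Thus $w_0$ is a unit, $\mathfrak a=I$, and
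$$Q\cong\cO^h\oplus\cO/I,$$
with $\varepsilon$ an isomorphism on the second summand.

\step{Step 4: A family which is not clean.}
Shrinking $S$ around $s$, choose $y\in R$ vanishing at $s$ such that $R'=R/(y)$ is a curve. Let $K'$ be its fraction field. Since $R'$ is smooth, $R/(y^2)\cong R'[y]/(y^2)$. We regard $W'=M\otimes_RR/(y^2)$ as a family over $R'$.

Put $A=K'[y]/(y^2)$. Let $\cD'\subseteq\End_k(A)$ be the ring of differential operators on the $K'$-space $A$. It is a $2\times2$ matrix ring over the differential operators on $K'$, so it is divisible. It is also an $\cO$-module, since the maximal ideal of $A\otimes A$ corresponding to the diagonal acts locally nilpotently on it. By Step 3,
$$E(W')=\Hom_\cO(Q,\cD')=A\oplus(\cD')^h.$$
The second summand is the largest divisible submodule. It consists of generic morphisms of the family $M$, so it is nilpotent by (\ref{L:HS}). Hence $W'$ is moving, and $\overline E(W')\cong A$ is not semisimple.

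The fibre $W'_p$ is a self-extension of $M_p$ killed by $F$, so it lies in $\gen{M_p}$. By (\ref{P:dirty}), $M_p$ is not mild for almost all points $p$ of $R'$. But this curve passes through $s$, so it has infinitely many very general points. This is a contradiction.
\end{proof}

\noindent{\bf Proof of Theorem (\ref{T:uniform}).}
Combine (\ref{P:param})(2) with (\ref{L:wild}).\hfill$\square$

\medskip
\noindent{\bf Proof of Theorem (\ref{T:main}).}
If $\cC$ is not wild, then no $\gen M$ with $M\in\cC$ is wild. So $\cC$ is tame, by (\ref{T:uniform}).

If $\cC$ is wild, the one-dimensional $k\gen{a,b}$-modules give a family $M$ over the plane whose fibres are pairwise non-isomorphic indecomposables of $\cC$. For a family $W$ over a curve, the constructible set $\{(p,s)\mid M_p\cong W_s\}$ projects injectively to the curve. So its image in the plane has dimension at most one. Finitely many such images and finitely many points cannot cover the plane. Hence $\cC$ is not tame.\hfill$\square$

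\section{The tame case}

In this section $\cC$ is as in (\ref{T:main}) and is tame. By (\ref{L:wild}), all its modules are mild. The following lemma plays the role of the description of Hom-spaces over tame algebras in \cite{BDZZ}.

\begin{lemma}\label{L:hom}
For each $d$ there are finitely many primitive families $Z^i$, satisfying the conclusions of (\ref{L:prim}), such that the sets $\Omega_i=\{s\mid Z^i_s\in\cC\}$ are infinite and:
\begin{enumerate}
\item almost every indecomposable of $\cC$ of dimension at most $d$ is isomorphic to some $Z^i_s[r]$ with $s\in\Omega_i$;
\item $Q(Z^i,Z^j)$ is locally free at $(t,s)$ whenever $s\in\Omega_i$, $t\in\Omega_j$ and $(i,s)\neq(j,t)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take the families given by tameness in the dimensions up to $d$. Discard those having only finitely many isomorphism classes of indecomposables of $\cC$ among their fibres. The remaining ones have indecomposable general fibre and satisfy the hypotheses of (\ref{L:HS}) and (\ref{L:F}). They are clean by (\ref{P:dirty}). Now (\ref{P:clean}) gives primitive families satisfying (1). By (\ref{L:equiv}), we may take them pairwise inequivalent, each with pairwise non-isomorphic fibres. Shrinking the curves does not affect (1).

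The locus where $Q(Z^i,Z^j)$ is not locally free is a finite union of points and irreducible curves. By shrinking, we can remove from $\Omega_j\times\Omega_i$ the components which meet it in a finite set, and those which are fibres of a projection.

Let $\Gamma$ be any other component, and let $W,W'$ be the pullbacks of $Z^i,Z^j$ to a smooth affine open part of $\Gamma$. The family $W\oplus W'$ satisfies the hypothesis of (\ref{L:HS}) and has infinitely many fibres in $\cC$, so it is clean. We have $\delta(W)=\delta(W')=1$. Moreover, $Q(W,W')_I$ is not free, because $\dim\Hom_\Lambda(Z^i_s,Z^j_t)$ exceeds its least value along $\Gamma$. By (\ref{P:clean}), $W_p\cong W'_p$ for almost all $p$. This forces $i=j$ and $\Gamma$ to be the diagonal.
\end{proof}

\noindent{\bf Proof of Theorem (\ref{T:strict}).}
Take the families of (\ref{L:hom}). For $s\in\Omega_i$, the modules $Z^i_s[r]$ are indecomposables of $\cC$, by (\ref{L:prim}). By the Krull-Schmidt theorem, it remains to see that $Z^i_s[r]\not\cong Z^i_t[r]$ for distinct $s,t\in\Omega_i$. By (\ref{L:hom})(2), all morphisms between these two modules, in both directions, are generic. So none is invertible, by (\ref{L:HS}).

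If $\Omega_i$ is constructible, it is cofinite, and we shrink $R_i$ to it.\hfill$\square$

\medskip
\noindent{\bf Proof of Theorem (\ref{T:AR}).}
Apply (\ref{L:hom}) to $d'$, and let $M=Z^i_s[r]$ with $s\in\Omega_i$. Write $R$ for the curve of $Z^i$. Tensoring $Z^i$ with the almost split sequence of finite-dimensional $R$-modules ending in $R/\fm_s^r$ gives an exact sequence
$$0\longrightarrow M\longrightarrow Z^i_s[r-1]\oplus Z^i_s[r+1]\longrightarrow M\longrightarrow0$$
in $\cC$. It does not split, by the Krull-Schmidt theorem. Let $f:M''\to M$ be a non-isomorphism, with $M''\in\cC$ indecomposable of dimension at most $d'$. We show that $f$ lifts.

If $M''$ is one of the finitely many exceptions in (\ref{L:hom})(1), then $\Hom_\Lambda(M'',Z^i\otimes_R-)$ is exact on $R_s$-modules for almost all $s$, as in the proof of (\ref{L:F}). We exclude the other points $s$.

If $M''=Z^j_t[n]$ with $t\in\Omega_j$ and $(j,t)\neq(i,s)$, then $f$ is generic, so it lifts.

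If $M''=Z^i_s[n]$, then $f$ is the sum of a generic morphism and some $1\otimes u$. By (\ref{L:prim})(2), $u$ is not an isomorphism. So both summands lift. This proves the first assertion.

Now let $\Lambda$ be finite-dimensional and $\cC$ contravariantly finite and resolving. By \cite{AR}(3.6), the middle term of a short exact sequence has a right $\cC$-approximation which is an extension of right $\cC$-approximations of the end terms. So there is a constant $c$ such that every module $N$ has a right $\cC$-approximation of dimension at most $c\dim N$.

Let $N\to M$ be minimal right almost split in $\Lambda\md$; then $\dim N$ is bounded in terms of $d$. Composing with such an approximation gives a non-retraction $M''\to M$ in $\cC$ through which all non-retractions from $\cC$ factor. Its source has dimension at most some $d'$ depending only on $d$. For this $d'$, the sequence above is almost split in $\cC$ for almost every $M$.\hfill$\square$

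\section{The limits of the theorem}

We end by showing that the curves in (\ref{D:tame}) cannot be taken rational, and that closure under direct sums and summands alone does not give a dichotomy.

\begin{example}\label{E:elliptic}
Let $f(x,y,z)$ define a smooth plane cubic. Consider the quiver with vertices $0,1,2,3$ and three arrows $x,y,z$ from each $i<3$ to $i+1$. Let $\Lambda$ be its path algebra modulo the commutativity relations and $f(x,y,z)=0$. Let $\cC$ consist of the modules on which the three arrows $z$ act bijectively.

This category is closed under extensions and direct summands. Identifying the four spaces by means of $z$ gives an equivalence with $R\md$, where $R=k[x,y]/(f(x,y,1))$. So $\cC$ is tame, and hence not wild.

Its $4$-dimensional modules are classified by the points of $R$. A family over a rational curve with infinitely many of these among its fibres would give a non-constant map from that curve to the cubic, which is impossible. So $\cC$ is not tame in the sense of rational parametrizations.
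\end{example}

\begin{example}
Over the quiver with two vertices and three parallel arrows, consider the direct sums of indecomposables of dimension vector $(1,1)$. These indecomposables are parametrized by a projective plane, so the category is not tame. Their dimension is bounded, so it is not wild.
\end{example}

\end{document}
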